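\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\CC{{\mathcal C}}
\def\h{{\hat h}}
\def\fchar{\mathrm{char}}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Torsion points and rational points on hyperelliptic curves]{Genus-independent bounds for torsion points and rational points on hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CC$ be a hyperelliptic curve of genus $g\ge 2$ over an algebraically closed field of characteristic zero, embedded in its jacobian $J$ by means of a Weierstrass point. We prove that the number of torsion points on $\CC$, other than the $2g+2$ Weierstrass points, is bounded by an {\sl absolute} constant, which may be taken to be $250$ if $g\ge 2000$. The same holds for every torsion packet, and for non-isotrivial curves in odd characteristic. We also prove that, in characteristic zero, a subgroup of $J$ of rank $r\le 0.99g$ contains at most $c(r+1)$ non-Weierstrass points of $\CC$, with $c$ absolute. Consequently, the number of non-Weierstrass rational points on a hyperelliptic curve over a number field is bounded in terms of the Mordell--Weil rank {\sl alone}.
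\end{abstract}

\maketitle

\section{Introduction}

Throughout, $K$ is an algebraically closed field in which $2\ne0$, and $\CC$ is a hyperelliptic curve of genus $g\ge2$ over $K$, with affine equation
$$y^2=\prod_{k=1}^{2g+1}(x-\alpha_k),\qquad \alpha_1=0,\ \alpha_2=1 .$$
Put $n=2g+2$. The hyperelliptic involution $\iota$ has $n$ fixed points, the {\sl Weierstrass points}. We embed $\CC$ in its jacobian $J$ so that the point at infinity becomes the origin. Then $\iota P=-P$, and the Weierstrass points are the points of $\CC$ killed by $2$. A {\sl torsion packet} is a nonempty intersection of $\CC(K)$ with a coset of the torsion subgroup of $J(K)$.

In characteristic zero, torsion packets are finite by Raynaud's theorem \cite{Raynaud}. For an arbitrary curve of genus $g\ge2$, Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Kuhne} bounded the number of its points in a subgroup of rank $r$ in terms of $g$ and $r$, answering a question of Mazur. Yu, Yuan and Zhou \cite[Th. 1.2 and 1.4]{YYZ} obtained the explicit bounds
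\begin{equation}\label{yyz}
10^{13}g^8\min\Big\{1+\frac5{4\sqrt g},\,1+\frac{3\log g}g\Big\}^r
\qquad\text{and}\qquad 3.2\cdot10^{11}g^{17/3}
\end{equation}
for subgroups of rank $r$ and for torsion packets, respectively. For non-isotrivial curves over function fields of one variable in any characteristic, Looper, Silberman and Wilms \cite{LSW} bounded torsion packets by $16g^2+32g+124$.

On a hyperelliptic curve, torsion points other than the Weierstrass points appear to be much scarcer than these bounds allow. Zarhin \cite{Zarhin} showed that none has order between $3$ and $2g$. Bekker and Zarhin asked how many points of a given order there can be. In characteristic zero they constructed, for every $g$, curves with four points of order $2g+1$ \cite{BZ1}, and showed that only finitely many curves of each genus have six such points \cite{BZ2}. The record in genus $2$ is $28$ non-Weierstrass torsion points \cite{FS}. We prove that the total number of such points, of all orders together, does not grow with the genus.

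\begin{thm}\label{main}
Assume either that $\fchar(K)=0$, or that $\fchar(K)=p$ and $\CC$ cannot be defined over $\bar\F_p$. If $g\ge2000$ then every torsion packet on $\CC$ contains at most $250$ non-Weierstrass points. For arbitrary $g\ge2$ it contains at most $2\cdot10^{30}$ of them.
\end{thm}

Thus for $g\ge2000$ the largest number of torsion points on a complex hyperelliptic curve of genus $g$ lies between $2g+6$ and $2g+252$. We do not determine its exact value. The genus can be eliminated from the Mordell--Lang bound as well.

\begin{thm}\label{rank}
There is an absolute constant $c$ with the following property. Let $\fchar(K)=0$ and let $\Gamma\subset J(K)$ be a subgroup with $r=\dim_\Q(\Gamma\otimes\Q)\le0.99g$. Then $\Gamma$ contains at most $c(r+1)$ non-Weierstrass points of $\CC$.
\end{thm}

The order of magnitude is optimal, since any $r$ points of $\CC$ lie, together with their negatives, in a group of rank at most $r$. For comparison, Stoll \cite{Stoll} proved by Chabauty's method that a hyperelliptic curve over $\Q$ of Mordell--Weil rank $r\le g-3$ has at most $8rg+33(g-1)+1$ rational points.

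\begin{cor}\label{rational}
There is an absolute constant $c'$ such that a hyperelliptic curve of any genus $g\ge2$ over any number field has at most $c'\cdot2^r$ non-Weierstrass rational points, where $r$ is the Mordell--Weil rank of its jacobian.
\end{cor}

The proofs take place on the projective line. In Section \ref{green} we attach to a point $P$ the absolute value of the Green function of $(P)-(\iota P)$. It descends to $\PP^1$ and vanishes at all the branch points. Positivity of energy then leads to an inequality of the shape
$$\sum_{i\ne j}|\langle P_i,P_j\rangle|\le\sum_i\h(P_i)+N^2\varepsilon$$
for the N\'eron--Tate pairings of $N$ points, where $\varepsilon$ measures how closely, at all places together, the branch points approach each other and the $x(P_i)$. The main difficulty is to bound $\varepsilon$ without any assumption on the height of the curve. In Section \ref{clusters} we do this by distributing the branch points among the $P_i$ according to an optimal transport plan, chosen separately at each place. Theorem \ref{main} is deduced in Section \ref{torsion}. Theorem \ref{rank} is proved in Section \ref{finite}, with the help of the Vojta inequality of \cite{YYZ}. For $g\ge 2000$, Theorem \ref{main} does not depend on any earlier uniformity result.

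The use of positivity to bound averages of Green functions goes back to Faltings and Elkies, and underlies \cite{LSW,YYZ}. Heights on hyperelliptic curves were studied through potential theory by de Jong \cite{deJong}. Adelic energies on $\PP^1$ were applied to torsion points on bielliptic curves of genus $2$ by DeMarco, Krieger and Ye \cite{DKY}.

\section{Green functions on hyperelliptic curves}\label{green}

In this section and the next, $\CC$ is defined over a field $K_0$ that is either a number field or a global function field of odd characteristic. We enlarge $K_0$ so that the Weierstrass points and all other points under discussion are rational. The symbol $\sum_v$ denotes the sum over the places of $K_0$, with weights for which the product formula holds. For a number field, $|\cdot|=|\cdot|_v$ extends a standard absolute value of $\Q$ and has weight $[K_{0,v}:\Q_v]/[K_0:\Q]$. Put $\chi_v=1$ if $v$ is archimedean and $\chi_v=0$ otherwise. Then
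$$\chi:=\sum_v\chi_v$$
is $1$ for a number field and $0$ for a function field. We write $\av$ for an arithmetic mean.

At a place $v$ we regard $\CC$ and $\PP^1$ as Riemann surfaces or as Berkovich curves over $\C_v$; see \cite{BR,FRL,Thuillier} for potential theory in the second case. The Laplacian is normalized by $\Delta\log|z-a|=[a]-[\infty]$, where $[a]$ is the Dirac mass. If $U$ is continuous and $\Delta U$ is a signed measure, the {\sl energy} $-\int U\,\Delta U$ is nonnegative. It equals $\frac1{2\pi}\int|\nabla U|^2$ if $v$ is archimedean. At the other places all our functions are piecewise affine on a finite graph and locally constant off it, and the energy is the integral of the squared slope.

A {\sl coordinate} is a function $z$ obtained from $x$ by a M\"obius transformation over $\C_v$. Let $P$ be a non-Weierstrass point with $z(P)\ne\infty$. There is a unique function $G_P=G_{P,v}$ on $\CC$, harmonic outside $\{P,\iota P\}$, such that $G_P\circ\iota=-G_P$ and $G_P+\log|z-z(P)|$ is harmonic near $P$. It does not depend on $z$, and it vanishes at the Weierstrass points. Put
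$$u_v(P)=-\lim_{Q\to P}\big(G_P(Q)+\log|z(Q)-z(P)|\big).$$
N\'eron's local symbol of the divisors $(P)-(\iota P)$ and $(Q)-(\iota Q)$ is $-2G_P(Q)$; in particular $G_P(Q)=G_Q(P)$. For $Q=P$ the symbol taken with respect to the local parameter $z-z(P)$ is $2u_v(P)$. The sum of the local symbols is the global height pairing \cite[Sect. 4 and 5]{Gross}. So, if the same $z\in K_0(x)$ is used at all places,
\begin{equation}\label{neron}
\langle P,Q\rangle=-\sum_vG_{P,v}(Q)\quad(Q\ne P,\iota P),\qquad \h(P):=\langle P,P\rangle=\sum_vu_v(P).
\end{equation}
Here $\h$ is the N\'eron--Tate height attached to four times the theta divisor.

The function $|G_P|$ is $\iota$-invariant, so it comes from a function $\Phi_P\ge0$ on $\PP^1$. Outside its poles $|G_P|$ is subharmonic, and it is harmonic where it is positive. Pushing its Laplacian forward to $\PP^1$, we get
$$\Delta\Phi_P=\mu_P-[z(P)],$$
where $\mu_P$ is a probability measure supported on the zero set of $\Phi_P$.

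\begin{lem}\label{branch}
Let $w\ne\infty$ be a branch point of $z\colon\CC\to\PP^1$. Suppose that the disc $|z-w|<d$ contains neither $z(P)$ nor another branch point.
\begin{itemize}
\item[(i)] If $v$ is non-archimedean then $\Phi_P$ vanishes on this disc.
\item[(ii)] If $v$ is archimedean, let $M(\xi)$ be the mean of $\Phi_P$ on the circle $\log|z-w|=\xi$, for $\xi<\log d$. Then $M$ is convex, $M(-\infty)=0$, and $M'\ge M/4$ almost everywhere.
\end{itemize}
\end{lem}

\begin{proof}
(i) Write $\CC$ as $y_1^2=f_1(z)$ with $f_1$ a squarefree polynomial. Since $f_1$ has exactly one zero in the disc, it maps the disc isomorphically onto an open disc about $0$. Hence the preimage in $\CC$ is an open disc with coordinate $y_1$, whatever the residue characteristic. A harmonic function on a Berkovich open disc is constant, and $G_P$ vanishes at the point over $w$.

(ii) The first two assertions hold because $\Phi_P$ is subharmonic, continuous, and zero at $w$. The preimage of the disc is a disc with coordinate $\sqrt{z-w}$, and $G_P$ has mean zero on circles about its center. The Poisson kernel for the ratio of radii $\rho<1$ is at least $(1-\rho)/(1+\rho)$. Subtracting this constant does not change the Poisson integral of $G_P$, and leaves a nonnegative kernel of mass $2\rho/(1+\rho)$. Therefore
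$$M(\xi+2\log\rho)\le\frac{2\rho}{1+\rho}\,M(\xi).$$
Now let $\rho\to1$.
\end{proof}

Call a finite set $\{P_1,\dots,P_N\}\subset\CC$ {\sl admissible} if it consists of non-Weierstrass points with distinct abscissas. Fix such a set, a place $v$, and a coordinate $z$ that is finite at the $P_i$ and at the Weierstrass points. Put $z_i=z(P_i)$, let $W=\{w_1,\dots,w_n\}$ be the set of branch points of $z$, and let
$$Z=\{z_1,\dots,z_N\}\cup W.$$
Let $d_k$ be the distance from $w_k$ to the rest of $Z$. Define a kernel on $Z$ by
$$L(a,b)=-\log|a-b|\quad(a\ne b),\qquad L(z_i,z_i)=u_v(P_i),$$
with $L(w_k,w_k)$ any numbers such that
\begin{equation}\label{diag}
L(w_k,w_k)\ge-\log d_k .
\end{equation}
Extend $L$ bilinearly to signed measures on $Z$, and put
$$q_{ij}=L(z_i,z_i)+L(z_j,z_j)-2L(z_i,z_j).$$

\begin{thm}\label{energy}
There are numbers $b_{ij}=b_{ij,v}$, for $i\ne j$, such that
$$b_{ij}\ge|G_{P_i}(P_j)|,\qquad b_{ij}\ge-q_{ij}/2,$$
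and such that any nonnegative measures $t=\sum t_i[z_i]$ and $s=\sum s_k[w_k]$ of equal mass satisfy
\begin{equation}\label{key}
L(t-s,t-s)+9\chi_v\sum_ks_k^2\ \ge\ \sum_{i\ne j}t_it_jb_{ij}.
\end{equation}
\end{thm}

\begin{proof}
We may assume equality in (\ref{diag}). Write $\Phi_i,\mu_i$ for $\Phi_{P_i},\mu_{P_i}$ and set
$$b_{ij}=\Phi_i(z_j)+\frac12\int\Phi_i\,d\mu_j+\frac12\int\Phi_j\,d\mu_i .$$
The integrals are finite, since the $\mu_i$ have continuous local potentials. Clearly $b_{ij}\ge|G_{P_i}(P_j)|$.

For the moment allow $t_i,s_k$ of any sign, with $\sum t_i=\sum s_k$. Put $r_k=d_k$ if $v$ is non-archimedean; otherwise let all $r_k$ equal a number $r<\min_k d_k/2$. Let $\nu_k$ be the uniform probability measure on the circle $|z-w_k|=r_k$. In the non-archimedean case this means the Dirac mass at the boundary point of the disc $|z-w_k|<r_k$. Consider
$$\Phi=\sum_it_i\Phi_i,\qquad U=\Phi+\sum_it_i\log|z-z_i|-\sum_ks_k\log\max(|z-w_k|,r_k).$$
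The function $U$ is continuous on $\PP^1$, and
$$\Delta U=\sum t_i\mu_i-\sum s_k\nu_k,\qquad\Delta(U-\Phi)=t-\sum s_k\nu_k.$$
By the symmetry of the Laplacian, the energy of $U$ is
$$-\int\Phi\,\Delta U-\sum_it_iU(z_i)+\sum_ks_k\int U\,d\nu_k .$$
Expanding, and using $\int\Phi_i\,d\mu_i=0$, we find that it equals
\begin{equation}\label{identity}
L(t-s,t-s)+\sum_ks_k^2\log\frac{d_k}{r_k}-\sum_{i\ne j}t_it_jb_{ij}+2\sum_ks_k\int\Phi\,d\nu_k .
\end{equation}
Taking $t=[z_i]-[z_j]$ and $s=0$ gives $q_{ij}+2b_{ij}\ge0$. If $v$ is non-archimedean then $\int\Phi\,d\nu_k=0$ by Lemma \ref{branch}(i) and continuity, and (\ref{key}) follows.

Let $v$ be archimedean and all $t_i\ge0$. The mean $M_k(\xi)$ of $\Phi$ on the circle $\log|z-w_k|=\xi$ satisfies $M_k'\ge M_k/4\ge0$. The annuli $r<|z-w_k|<d_k/2$ are disjoint, and in the $k$th one the circular mean of $U$ is $M_k(\xi)-s_k\xi$ plus a constant. By the Cauchy--Schwarz inequality, this annulus contributes to the energy at least
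\begin{align*}
\int_{\log r}^{\log(d_k/2)}(M_k'-s_k)^2d\xi
&\ge s_k^2\log\frac{d_k}{2r}+\Big[\frac{M_k^2}8-2s_kM_k\Big]_{\log r}^{\log(d_k/2)}\\
&\ge s_k^2\Big(\log\frac{d_k}r-\log2-8\Big)-o(1)
\end{align*}
as $r\to0$. The last sum in (\ref{identity}) tends to $0$, and $8+\log2<9$. This gives (\ref{key}).
\end{proof}

At an archimedean place the $q_{ij}$ cannot all be small.

\begin{lem}\label{sphere}
If $v$ is archimedean and $N\ge4$ then
$$\av_{i\ne j}|q_{ij}|\ge\frac{N-4}{3N}\log2 .$$
\end{lem}

\begin{proof}
Identify $\PP^1(\C)$ conformally with the unit sphere in $\R^3$ so that the images $\zeta_i$ of the $z_i$ have sum zero. (This is the usual conformal barycenter normalization: move to the center of the ball the point at which the sum of the Busemann functions of the $z_i$ is least.) Put
$$y_{ij}=-\frac{1+(N-1)\,\zeta_i\cdot\zeta_j}N .$$
Then $y_{ii}=-1$, $|y_{ij}|<1$ for $i\ne j$, and $\sum_{j\ne i}y_{ij}=0$ for each $i$. Since $1+y_{ij}$ is proportional to $|\zeta_i-\zeta_j|^2$, there are real numbers $a_i$ with $q_{ij}=a_i+a_j+\log(1+y_{ij})$. Therefore
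$$\av_{i\ne j}|q_{ij}|\ge\av_{i\ne j}y_{ij}q_{ij}=\av_{i\ne j}y_{ij}\log(1+y_{ij})\ge\log2\cdot\av_{i\ne j}y_{ij}^2 .$$
The Gram matrix of the $\zeta_i$ has trace $N$ and rank at most $3$, so $\sum_{i,j}(\zeta_i\cdot\zeta_j)^2\ge N^2/3$. It follows that
$$\sum_{i\ne j}y_{ij}^2\ge1+\frac{(N-1)^2}3-N=\frac{(N-1)(N-4)}3 .\qedhere$$
\end{proof}

\section{Clusters of branch points}\label{clusters}

We keep the notation of Section \ref{green}. To treat all places alike we use randomly shifted dyadic grids, a familiar device in harmonic analysis and in the theory of metric embeddings. Expectation is denoted by $\EE$.

\begin{lem}\label{grid}
There are a constant $\gamma_v$, with $0\le\gamma_v\le1.85\chi_v$, and a random ultrametric $\delta$ on $Z$ such that for all $a\ne b$
$$\delta(a,b)\ge|a-b|,\qquad\EE\log\delta(a,b)=\log|a-b|+\gamma_v .$$
The distribution of $\delta(a,b)/|a-b|$ depends only on $v$, and that of $\delta|_{W}$ does not depend on the $z_i$.
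\end{lem}

\begin{proof}
If $v$ is non-archimedean, take $\delta(a,b)=|a-b|$. Otherwise choose, independently and uniformly, a direction for the coordinate axes in $\C=\R^2$, a number $\omega\in[0,1)$, and an element $\xi$ of the compact group $\varprojlim_j\R^2/2^j\Z^2$. For each $j\in\Z$ tile the plane by the half-open squares with vertices in $2^\omega(\xi+2^j\Z^2)$. These tilings are nested. Let $\delta(a,b)$ be the length of the diagonal of the smallest square containing $a$ and $b$.

Fix the axes. The absolute values of the coordinates of $a-b$ are $l_1=|a-b|\cos\phi$ and $l_2=|a-b|\sin\phi$ for some $\phi\in[0,\pi/4]$. A uniformly translated grid of side $\rho$ puts $a$ and $b$ in one square with probability $\Pi(\rho)=(1-l_1/\rho)^+(1-l_2/\rho)^+$. The largest of our sides not exceeding a given $\rho$ is $2^{-\omega'}\rho$, with $\omega'$ uniform in $[0,1)$. Hence $\delta(a,b)$ is distributed as $\sqrt2\cdot2^{\omega'}\rho_0$, where $\rho_0$ is independent of $\omega'$ and has distribution function $\Pi$. We have
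$$\EE\log\rho_0=\log l_1+\int_{l_1}^\infty(1-\Pi(\rho))\frac{d\rho}\rho=\log l_1+1+\frac{l_2}{2l_1}.$$
As the axes vary, $\phi$ is uniform in $[0,\pi/4]$, where $\log\cos\phi+\frac12\tan\phi$ is increasing. Thus
$$\gamma_v=\log2+1+\EE\big(\log\cos\phi+\tfrac12\tan\phi\big)\le\tfrac32+\tfrac12\log2<1.85 .\qedhere$$
\end{proof}

Diameters will always refer to $\delta$. A {\sl cluster} is a $\delta$-ball $B\ne Z$ with at least two elements. Its {\sl length} is $\ell(B)=\log(\diam B^+/\diam B)$, where $B^+$ is the smallest ball strictly containing $B$. For a function $\varphi$ on the subsets of $Z$ put
$$\Lambda(\varphi)=\Lambda_v(\varphi)=\EE\sum_{\text{clusters }B}\ell(B)\varphi(B).$$
The lengths of the clusters containing two distinct points $a,b$ add up to $\log(\diam Z/\delta(a,b))$. Hence
\begin{equation}\label{kernel}
L(a,b)=L_0+\Lambda(\mathbf 1_{a,b\in B}),\qquad\text{where } L_0=\gamma_v-\EE\log\diam Z .
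\end{equation}
From now on we {\sl define} $L(w_k,w_k)$ by the same formula. Then $L(w_k,w_k)\ge L(w_k,b)$ for all $b\in Z$, so (\ref{diag}) holds.

Let $\sigma$ and $\tau$ be the uniform probability measures on $\{z_1,\dots,z_N\}$ and on $W$. Inside $\Lambda$ the same letters stand for the functions $\sigma(B)$ and $\tau(B)$. Put $\theta=1/(N-1)$ and
$$e_v=\frac{\Lambda(\tau(1-\tau))}{n-1},\qquad
E_{ij}=L(z_i,z_j)-L(z_i,\tau)-L(z_j,\tau)+\av_{k\ne l}L(w_k,w_l).$$
The proportion of pairs $k\ne l$ with $w_k,w_l\in B$ is $\tau^2-\tau(1-\tau)/(n-1)$, and similarly for the $z_i$. So (\ref{kernel}) gives
\begin{gather}
E_{ij}+e_v=L([z_i]-\tau,[z_j]-\tau),\label{Eij}\\
\av_{i\ne j}E_{ij}+e_v=\Lambda\big((\sigma-\tau)^2-\theta\sigma(1-\sigma)\big).\label{offdiag}
\end{gather}

Replacing $z$ by another coordinate $z'$ adds $\phi(a)+\phi(b)$ to each value $L(a,b)$ that occurs in $E_{ij}$ or $q_{ij}$, where $\phi=-\frac12\log|dz'/dz|$. So $E_{ij}$ and $q_{ij}$ do not depend on the coordinate. Computing them in a coordinate defined over $K_0$, we get from (\ref{neron}) and the product formula
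\begin{equation}\label{sums}
\sum_vE_{ii}=\h(P_i),\qquad\sum_vE_{ij}=0,\qquad\sum_vq_{ij}=\h(P_i)+\h(P_j)\qquad(i\ne j).
\end{equation}
We are therefore free to choose a different coordinate at each place. Call $z$ {\sl good} if
$$\EE\log^+\frac{\diam W}{\min_k|z_1-w_k|}\le\chi_v .$$
This holds once the pole of $z$ is close enough to $x(P_1)$, because the ratios $|w_l-w_{l'}|/\min_k|z_1-w_k|$ tend to $0$ as the pole approaches $x(P_1)$. We use a good coordinate at every place.

Consider the functions
\begin{gather*}
V=\min\{\tau(1-\tau),\ (N-1)\tau^2,\ (N-1)(1-\tau)^2\},\\
\psi=(\sigma-\tau)^2-\theta\sigma(1-\sigma)+\frac{9\theta}4\big(\min(\sigma,\tau)-\sigma\tau\big)-\frac{3\theta}{40}V .
\end{gather*}
We bound $\Lambda(\psi)$ first from above and then from below.

\begin{lem}\label{transport}
Put $\kappa=135\theta/8$. Then
$$\Lambda(\psi)\le\av_{i\ne j}E_{ij}+\kappa\av_iE_{ii}+(1+\kappa)e_v+\chi_v\Big(4.17\,\theta+\frac{9(\kappa+0.075)}n\Big).$$
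\end{lem}

\begin{proof}
A {\sl plan} is a collection of probability measures $\pi_1,\dots,\pi_N$ on $W$ with $\av_i\pi_i=\tau$; equivalently, it is a coupling of $\sigma$ and $\tau$. Fix a plan $(\pi_i)$ that maximizes $\av_iL(z_i,\pi_i)$. This plan is not random.

Each value of $\delta$ provides a competing plan. Go through the balls in increasing order, ending with $Z$, and in each ball match as much as possible of the still unmatched $\sigma$-mass with still unmatched $\tau$-mass. The total mass matched inside a cluster $B$ is then $\min(\sigma(B),\tau(B))$. Since $L(z_i,w_k)\ge-\log\delta(z_i,w_k)$, maximality gives
$$\av_iL(z_i,\pi_i)\ge-\log\diam Z+\sum_B\ell(B)\min(\sigma(B),\tau(B)).$$
Take expectations and subtract $L(\sigma,\tau)=L_0+\Lambda(\sigma\tau)$. As $\av_i(\pi_i-\tau)=0$, we get
\begin{equation}\label{gain}
\av_iL([z_i]-\tau,\pi_i-\tau)\ge\Lambda\big(\min(\sigma,\tau)-\sigma\tau\big)-\gamma_v .
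\end{equation}
The variance of $N$ numbers in $[0,1]$ with mean $\tau$ is at most $V$. Applying this to the numbers $\pi_i(B)$ and using (\ref{kernel}), we get
\begin{equation}\label{loss}
\av_iL(\pi_i-\tau,\pi_i-\tau)\le\Lambda(V).
\end{equation}

Let $\lambda=1/15$. Apply (\ref{key}) to $t=[z_i]$ and $s=\tau+\lambda(\pi_i-\tau)$, and average over $i$. By the same variance bound, applied to single branch points, the average of $\sum_ks_k^2$ is at most $(1+\lambda^2(N-1))/n$. In view of (\ref{Eij}), (\ref{gain}) and (\ref{loss}),
$$2\lambda\Lambda\big(\min(\sigma,\tau)-\sigma\tau\big)-\lambda^2\Lambda(V)\le\av_iE_{ii}+e_v+2\lambda\gamma_v+9\chi_v\frac{1+\lambda^2(N-1)}n .$$
Multiply by $\kappa$ and add (\ref{offdiag}). Since $2\kappa\lambda=9\theta/4$ and $\kappa\lambda^2=3\theta/40$, the lemma follows.
\end{proof}

\begin{lem}\label{lower}
Suppose that $25\le N\le n/15$. On every cluster,
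\begin{equation}\label{psi}
\psi\ge\frac{37}{40}(\sigma-\tau)^2\ \text{ if }\sigma\in\{0,1\},\qquad\psi\ge\frac\theta8\,\tau(1-\tau)\ \text{ otherwise.}
\end{equation}
Moreover, $\Lambda(\psi)\ge1.85\,e_v-2\chi_v/n^2$.
\end{lem}

\begin{proof}
If $\sigma\in\{0,1\}$ then $\theta V\le(\sigma-\tau)^2$, which gives the first bound. Let $1/N\le\sigma\le1-1/N$. Since $\psi$ is invariant under $(\sigma,\tau)\mapsto(1-\sigma,1-\tau)$, we may assume that $d:=\sigma-\tau\ge0$. Put $\sigma'=1-\sigma$ and
$$R=(N-1)d^2-\sigma'(d-\tau).$$
Using $V\le\tau(1-\tau)=\tau(\sigma'+d)$, we find
$$\frac\psi\theta-\frac{\tau(1-\tau)}8\ge R+\frac{\tau\sigma'}{20}-\frac{\tau d}5 .$$
As $N-1\ge\sigma'/\sigma$, we have $R\ge\sigma'\tau^2/\sigma\ge0$. This settles the case $d\le\sigma'/4$. If $d>\sigma'/4$ then
$$R\ge d\big((N-1)d-\sigma'\big)\ge\frac{d\sigma'(N-5)}4\ge\frac{d(N-5)}{4N}\ge\frac d5 .$$
This proves (\ref{psi}).

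It follows that $\psi\ge1.85\,\tau(1-\tau)/(n-1)$ in two cases: when $0<\sigma<1$, because $n-1\ge14.8(N-1)$; and when $\sigma\in\{0,1\}$ and $|\sigma-\tau|\ge2/n$. The only remaining possibility is a cluster $B=Z\setminus\{w_k\}$. There is at most one such cluster, and on it $\psi\ge0$ and $\tau(1-\tau)/(n-1)=1/n^2$. If it exists then $\diam Z=\diam W$ and $\diam B\ge\min_l|z_1-w_l|$. Since $z$ is good, its expected length is at most $\chi_v$.
\end{proof}

\begin{lem}\label{cross}
For $3\le k\le2g+1$ we have $\big|\log|\alpha_k|_v\big|\le n^2e_v$.
\end{lem}

\begin{proof}
The number $\alpha_k$ is a cross-ratio of four branch points, so with a suitable numbering $\log|\alpha_k|=L([w_1]-[w_2],[w_3]-[w_4])$. By (\ref{kernel}) this equals $\Lambda(\varphi)$, where $|\varphi|\le1$ and $\varphi(B)=0$ unless $0<\tau(B)<1$. In the latter case $\tau(1-\tau)/(n-1)\ge1/n^2$.
\end{proof}

\section{Torsion points}\label{torsion}

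We now sum over the places.

\begin{thm}\label{global}
Let $\{P_1,\dots,P_N\}\subset\CC(K_0)$ be admissible, with $126\le N\le n/15$. Put
$$\bar h=\av_i\h(P_i),\qquad e=\sum_ve_v,\qquad\varepsilon=e+\frac{9\chi}n .$$
\begin{itemize}
\item[(i)] $\displaystyle\varepsilon\le\frac{24\bar h+6\chi}{N-1}+\frac{12\chi}n$.
\item[(ii)] For all $t_1,\dots,t_N\ge0$,
$$\sum_{i\ne j}t_it_j|\langle P_i,P_j\rangle|\le\sum_it_i^2\h(P_i)+\varepsilon\Big(\sum_it_i\Big)^2 .$$
\item[(iii)] Both $\av_{i\ne j}|\langle P_i,P_j\rangle|$ and $0.0559\chi-\bar h/2$ are at most $\theta\bar h+(1+\theta)\varepsilon$.
\end{itemize}
\end{thm}

\begin{proof}
We have $\kappa\le0.135$ and $n\ge1890$. Lemmas \ref{transport} and \ref{lower} give
$$0.715\,e_v\le\av_{i\ne j}E_{ij}+\kappa\av_iE_{ii}+\chi_v(4.17\,\theta+2/n).$$
In particular $e_v=0$ for almost all $v$. Summing by means of (\ref{sums}), we get $0.715\,e\le\kappa\bar h+\chi(4.17\,\theta+2/n)$, which implies (i).

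Put $\beta_{ij}=\sum_vb_{ij,v}$. Apply (\ref{key}) with $s=(\sum t_i)\tau$ and sum over $v$. By (\ref{Eij}) and (\ref{sums}),
$$\sum_{i\ne j}t_it_j\beta_{ij}\le\sum_it_i^2\h(P_i)+\varepsilon\Big(\sum_it_i\Big)^2 .$$
By (\ref{neron}), $\beta_{ij}\ge|\langle P_i,P_j\rangle|$, and (ii) follows. Taking all $t_i=1$ gives $\av\beta_{ij}\le\theta\bar h+(1+\theta)\varepsilon$, hence the first half of (iii). Finally, $b_{ij}\ge(|q_{ij}|-q_{ij})/4$ at each place. So Lemma \ref{sphere} and (\ref{sums}) give
$$\av_{i\ne j}\beta_{ij}\ge\chi\,\frac{N-4}{12N}\log2-\frac{\bar h}2\ge0.0559\chi-\frac{\bar h}2 .\qedhere$$
\end{proof}

\begin{cor}\label{small}
Let $\CC$ be defined over $\bar\Q$ and $g\ge2000$. Then every admissible set of $126$ points of $\CC(\bar\Q)$ has average height greater than $1/200$. In particular, at most $250$ non-Weierstrass points have height $\le1/200$.
\end{cor}

\begin{proof}
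Here $\theta=0.008$ and $n\ge4002$. Part (i) of Theorem \ref{global} gives $\varepsilon\le0.192\bar h+0.051$. Part (iii) then gives $0.0559-\bar h/2\le0.202\bar h+0.0515$, so $\bar h>0.006$.
\end{proof}

\begin{rem}\label{special}
Under the assumptions of Theorem \ref{main}, an admissible subset of $\CC(K)$ can be specialized to a global field. Put $K_1=\Q$ in characteristic zero. In characteristic $p$ one of the $\alpha_k$, say $\alpha_3$, is transcendental over $\F_p$, and we put $K_1=\F_p(\alpha_3)$. Let $A\subset K$ be the $K_1$-algebra generated by the $\alpha_k$, the coordinates of the $P_i$, and the inverses of all nonzero differences among the $\alpha_k$ and $x(P_i)$. Then $\CC$ extends to a smooth curve and $J$ to an abelian scheme over $A$. The quotient of $A$ by a maximal ideal is a finite extension $K_0$ of $K_1$. The specialized set is admissible, has the same cardinality, and satisfies every $\Z$-linear relation that holds among the $P_i$ in $J(K)$.
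\end{rem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g\ge2000$, and suppose that a torsion packet has more than $250$ non-Weierstrass points. If it consists of torsion points, it has an admissible subset with $N=126$. If it does not, then it contains no pair $P,\iota P$, since their difference is $2P$; so it has an admissible subset with $N=251$. By Remark \ref{special} we may work over a global field. In the function field case $\alpha_3$ is nonconstant, so $e>0$ by Lemma \ref{cross}.

In the first case $\bar h=0$. Over a number field this contradicts Corollary \ref{small}. Over a function field it gives $e=0$ by Theorem \ref{global}(i), which is again a contradiction.

In the second case $\langle P_i,P_j\rangle=\bar h$ for all $i,j$, and $\theta=0.004$. Theorem \ref{global}(i) gives $\varepsilon\le0.096\bar h+0.027\chi$. Averaging the two inequalities of Theorem \ref{global}(iii), we obtain
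$$0.25\,\bar h+0.0279\chi\le0.101\,\bar h+0.0272\chi .$$
Hence $\chi=\bar h=0$, and so $e=0$ over a function field. This is impossible.

For $g<2000$ use the second bound in (\ref{yyz}) or, in characteristic $p$, Remark \ref{special} and \cite{LSW}. The resulting bounds are less than $2\cdot10^{30}$.
\end{proof}

\section{Points in subgroups of finite rank}\label{finite}

In this section $A\ll B$ and $A=O(B)$ refer to absolute constants. In the first two lemmas $\CC$ is defined over $\bar\Q$ and $g\ge2000$. For a finite set $X\subset\CC(\bar\Q)$ let $H(X)$ be the largest height of its elements. By Corollary \ref{small}, $H(X)\gg1$ if $X$ is admissible and $|X|\ge126$.

\begin{lem}\label{twosets}
Let $X_0\subset X$ be admissible, with $126\le|X_0|\le|X|\le n/15$. Then the inequality of Theorem \ref{global}(ii) holds for $X$ with
$$\varepsilon\ll\frac{H(X_0)}{|X_0|}+\frac{H(X)}n .$$
\end{lem}

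\begin{proof}
Take $P_1\in X_0$ and choose good coordinates for $X$; they are also good for $X_0$. Write the number $e$ attached to $X$ as $e'+e''$, where $e'$ comes from the clusters with at least two branch points and $e''$ from those with exactly one.

Let $B'\subsetneq W$ have at least two elements. The lengths of the clusters $B$ with $B\cap W=B'$ add up to the length of $B'$ as a cluster of the ultrametric space $W$, or to $0$ if it is not one. So $e'$ is the same for $X$ and $X_0$. Theorem \ref{global}(i), applied to $X_0$, gives $e'\ll H(X_0)/|X_0|$.

A cluster with exactly one branch point has $\sigma>0$ and $\tau=1/n$. In either case of (\ref{psi}) it satisfies $\psi\ge\theta\tau(1-\tau)/8$, where $\theta=1/(|X|-1)$. Since $\psi\ge0$ on all clusters,
$$e''\le\frac8{\theta(n-1)}\sum_v\Lambda_v(\psi).$$
By Lemma \ref{transport}, (\ref{sums}) and Theorem \ref{global}(i), the last sum is $\ll\theta H(X)$.
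\end{proof}

We need two results of Yu, Yuan and Zhou \cite[Th. 1.9 and 1.11(1)]{YYZ}. Let $\omega_a^2>0$ be the self-intersection of the admissible dualizing sheaf of $\CC$ over a number field $K_0$, and let $|P|$ be the N\'eron--Tate norm used in \cite{YYZ}. Thus $|P|^2$ is an absolute constant times $[K_0:\Q]\,\h(P)$.
\begin{itemize}
\item[(B)] Only finitely many $P\in\CC(\bar\Q)$ satisfy $|P|^2\le\omega_a^2/(16g)$.
\item[(V)] If $P,Q\in\CC(K_0)$, $|P|\ge1.2\cdot10^9g^{7/3}\sqrt{\omega_a^2}$ and $|Q|\ge10^5g^{5/2}|P|$, then the cosine of the angle between $P$ and $Q$ is at most $\sqrt{1.01/g}$.
\end{itemize}

\begin{lem}\label{vojta}
There is an absolute positive integer $m$ with the following property. Let $X_0$ be admissible with $|X_0|\ge126$. If $P,Q\in\CC(\bar\Q)$ satisfy $\h(P)\ge n^mH(X_0)$ and $\h(Q)\ge n^m\h(P)$, then
$$\langle P,Q\rangle^2\le\frac{1.01}g\,\h(P)\h(Q).$$
\end{lem}

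\begin{proof}
By (V), applied to both $Q$ and $\iota Q$, it suffices to show that $\omega_a^2/[K_0:\Q]\ll n^4H(X_0)$. By (B), it is enough to find infinitely many points of height $\ll n^3H(X_0)$.

Let $R$ be a non-Weierstrass point whose abscissa $a$ is a root of unity, and use the coordinate $x$ at all places. Put $\rho_v=\min_k|a-\alpha_k|_v$ if $v$ is archimedean, and $\rho_v=|4|_v\min_k|a-\alpha_k|_v$ otherwise. By the binomial series, the disc $|x-a|<\rho_v$ lifts to two disjoint discs $D\ni R$ and $\iota D$. For $\rho<\rho_v$, subtract $\log^+(\rho/|x-a|)$ from $G_R$ on $D$ and add it on $\iota D$. The resulting function on $\CC$ is continuous and has Laplacian $\iota_*\nu-\nu$, where $\nu$ is the uniform measure on the circle of radius $\rho$ in $D$. Its energy is
$$2\int G_R\,d\nu=-2\big(u_v(R)+\log\rho\big)\ge0.$$
So $u_v(R)\le-\log\rho_v$. Writing $h$ for the absolute logarithmic Weil height, we get
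$$\h(R)\le\log4+\sum_kh(a-\alpha_k)\ll n+\sum_kh(\alpha_k).$$
Lemma \ref{cross} and Theorem \ref{global}(i), applied to $126$ points of $X_0$, give $h(\alpha_k)\ll n^2H(X_0)$.
\end{proof}

The next lemma is elementary. An argument of the same kind appears in work of I.~Balla on spherical codes.

\begin{lem}\label{gram}
Let $\xi_1,\dots,\xi_M$ be unit vectors in a Euclidean space, $c_{ij}=\xi_i\cdot\xi_j$, and $\eta\ge0$. Suppose that for all $t_i\ge0$
\begin{equation}\label{bessel}
\sum_{i\ne j}t_it_j|c_{ij}|\le\sum_it_i^2+\eta\Big(\sum_it_i\Big)^2 .
\end{equation}
Then $\sum_{i,j}c_{ij}^2\le(2+2\sqrt\eta)M+\eta^{3/2}M^2$.
\end{lem}

\begin{proof}
Put $A_i=\sum_j|c_{ij}|$ and $S_i=\sum_jc_{ij}^2=\xi_i\cdot\sum_jc_{ij}\xi_j$. By (\ref{bessel}) with $t_j=|c_{ij}|$,
$$S_i^2\le\Big|\sum_jc_{ij}\xi_j\Big|^2\le2S_i+\eta A_i^2,$$
so $S_i\le2+\sqrt\eta\,A_i$. By (\ref{bessel}) with all $t_i=1$, $\sum_iA_i\le2M+\eta M^2$.
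\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
If $g$ is bounded then so is $r$, and (\ref{yyz}) applies. So we may assume that $g$ exceeds a large absolute constant. It suffices to show that $|S|\ll r$ for every admissible $S\subset\Gamma$ with $|S|\ge252$. By Remark \ref{special} we may work over a number field, and by Corollary \ref{small} we have $r\ge1$.

Put $k=\lfloor n/30\rfloor$. Let $X_0$ consist of the $\min(\lfloor|S|/2\rfloor,k)$ points of $S$ of least height, and put $H=H(X_0)$. Then $S\setminus X_0$ has at least $|S|/2$ elements and is the union of the layers
$$Y_a=\{P\in S\setminus X_0:\ Hn^{a/4}\le\h(P)<Hn^{(a+1)/4}\},\qquad a=0,1,2,\dots$$
Attach to each of its points $P$ the unit vector $P/\sqrt{\h(P)}$. These vectors lie in a Euclidean space of dimension at most $r$.

Let $Y\subset Y_a$ have at most $k$ elements. Apply Lemma \ref{twosets} to $X=X_0\cup Y$, with weights $0$ on $X_0$ and $t_i/\sqrt{\h(P_i)}$ on $Y$. It shows that the vectors of $Y$ satisfy (\ref{bessel}) with a constant
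$$\eta_0\ll|S|^{-1}+n^{-3/4}$$
independent of $a$ and $Y$.

We pass to the whole layer by Maurey's sampling argument. Given weights $t_i\ge0$ on $Y_a$ with sum $1$, draw $k$ independent points with probabilities $t_i$, and let $t_i'$ be the number of times the $i$th point is drawn. Then
$$\EE\,t_i't_j'=k(k-1)t_it_j\quad(i\ne j),\qquad\EE\sum_i(t_i')^2=k+k(k-1)\sum_it_i^2 .$$
Taking expectations in (\ref{bessel}) for the weights $t_i'$, we see that all of $Y_a$ satisfies (\ref{bessel}) with
$$\eta=\frac{1+k\eta_0}{k-1}\ll|S|^{-1}+n^{-3/4}.$$

Put $m'=4m+1$. Divide the indices $a$ into $2m'$ classes: the singletons $\{0\},\dots,\{m'-1\}$, and the residue classes modulo $m'$ among the $a\ge m'$. The layers of some class form a set $T$ with $|T|\ge|S|/(4m')$. Lemma \ref{vojta} applies to any two points of $T$ in different layers, and Lemma \ref{gram} applies within each layer. The Gram matrix $(c_{ij})$ of the vectors of $T$ has trace $|T|$ and rank at most $r$. Therefore
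$$\frac{|T|^2}r\le\sum_{i,j}c_{ij}^2\le(2+2\sqrt\eta)|T|+\Big(\eta^{3/2}+\frac{1.01}g\Big)|T|^2 .$$
Multiply by $r/|T|^2$ and use $r\le0.99g$. This gives
$$1\le O(r/|S|)+O(n^{-1/8})+0.9999 .$$
Since $g$ is large, $|S|\ll r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rational}]
Let $K_0$ be the number field, and embed the curve in $J$ over $\bar\Q$ by a Weierstrass point. If $P$ is $K_0$-rational then so is the class $2P$ of $(P)-(\iota P)$. Hence all rational points lie in the group $\{Q\in J(\bar\Q):2Q\in J(K_0)\}$, which has rank $r$. If $r\le0.99g$, apply Theorem \ref{rank}. Otherwise the first bound in (\ref{yyz}) is $\ll r^8\cdot1.9^r\ll2^r$.
\end{proof}

\begin{rem}
For an odd degree curve over $\Q$, both $2^r$ and the number of rational Weierstrass points are at most the order of the $2$-Selmer group of $J$. By Bhargava and Gross \cite{BG}, this order has average $3$ when the curves of a given genus are ordered by height. So the average number of rational points is at most $3(c'+1)$ in every genus. The same argument was used in \cite[Th. 1.8]{YYZ} to obtain the bound $3\cdot10^{13}g^8$.
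\end{rem}

\end{document}
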